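\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Four-manifolds with almost extremal scalar curvature]{Four-manifolds with almost extremal scalar curvature and K\"ahler--Einstein orbifolds}
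\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
LeBrun used the Seiberg--Witten equations to prove a sharp lower bound for the volume of four-manifolds with scalar curvature at least $-4$. Equality holds only for K\"ahler--Einstein metrics. We prove that this theorem is stable. A sequence of Riemannian metrics which approaches equality with bounded Sobolev constant subconverges to a K\"ahler--Einstein orbifold, after the removal of sets of small volume and small boundary area. No volume is lost, and the plurigenera of the limit are determined by the four-manifold.
\end{abstract}

\maketitle

\section{Introduction}

The Yamabe invariant $\sigma(M)$ of a closed manifold is the supremum of the Yamabe constants of its conformal classes. When $\sigma(M)\le0$, a Yamabe metric attaining the supremum is Einstein, and one hopes to find Einstein metrics as limits of maximizing sequences \cite{Schoen,Anderson}. On the torus the invariant vanishes and the extremal metrics are flat, by Schoen--Yau \cite{SY1} and Gromov--Lawson \cite{GL}. In dimension four, negative values were computed by LeBrun \cite{L1,L2}. Call $c\in H^2(M^4)$ a \emph{monopole class} if it is the first Chern class of a spin$^c$ structure whose Seiberg--Witten equations have a solution for every metric. Examples are $c_1$ of a minimal surface of general type, and $c_1$ of a symplectic manifold with $b^+>1$ \cite{Taubes}. If $c^2>0$, LeBrun's estimate says that
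\begin{equation}\label{lebrun}
R(g)\ge-4\quad\Longrightarrow\quad \Vol(M,g)\ge V_{\min}:=2\pi^2c^2,
\end{equation}
and equality forces $g$ to be K\"ahler--Einstein. On a minimal surface of general type the bound is sharp, so that $\sigma(M)=-4\pi\sqrt{2c_1^2}$.

Gromov \cite{Gromov} asked whether rigidity theorems of this kind are stable. Distances are not the right thing to control, since shortcuts can be created at almost no cost in scalar curvature \cite{LNN,KX}. For the positive mass theorem in dimension three, Dong--Song \cite{DongSong} proved stability after removing sets of small boundary area. Other results impose extra structure. Chu--Lee \cite{CL} treated K\"ahler metrics on tori and Calabi--Yau manifolds, with an $L^p$ bound relative to a fixed metric. Bryden--Xie \cite{BX} treated tori with a lower Ricci bound. Kapovitch--Lott \cite{KL} used harmonic spinors to study almost Ricci-flat four-manifolds. Fang--Zhang--Zhang \cite{FZZ} used monopoles to identify limits of Ricci flows with bounded Ricci curvature. Lee--Naber--Neumayer \cite{LNN} assumed that the entropy is almost Euclidean, which rules out orbifold points.

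In this paper we prove the stability of \eqref{lebrun} for arbitrary Riemannian metrics with bounded Sobolev constant. There is no reference metric, no complex structure and no bound on the Ricci curvature, so the limit and its K\"ahler structure have to be constructed. Let $\tau$ be the signature of $M$, and put
\[
N(m)=\frac{m(m-1)}2\,c^2+\frac{c^2-\tau}8 .
\]

\begin{thm}\label{main}
Let $M$ be a closed connected oriented four-manifold with a monopole class $c$ such that $c^2>0$. Suppose $g_i$ are Riemannian metrics on $M$ such that, for some $\Lambda>0$,
\begin{enumerate}
\item[(i)] $R(g_i)\ge-4$;
\item[(ii)] $\Vol(M,g_i)\to2\pi^2c^2$;
\item[(iii)] $\|u\|_{L^4(g_i)}^2\le\Lambda\int_M(|\nabla u|^2+u^2)\,dV_{g_i}$ for all $u\in C^\infty(M)$.
\end{enumerate}
Then there is a compact, possibly disconnected, K\"ahler orbifold $(X,g_X)$ of complex dimension two, with finitely many singular points and $\Ric(g_X)=-g_X$, such that the following hold along a subsequence.
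\begin{enumerate}
\item[(a)] There are open sets $\Omega_i\subset M$ and smooth embeddings $F_i:\Omega_i\to X_{\rm reg}$ for which
\[
\sup_{\Omega_i}|F_i^*g_X-g_i|_{g_i},\quad \Vol_{g_i}(M\setminus\Omega_i),\quad \cH^3_{g_i}(\p\Omega_i),\quad \Vol(X\setminus F_i(\Omega_i))
\]
all tend to zero.
\item[(b)] For every $k$, the $k$-th eigenvalue of the Laplacian of $g_i$ converges to that of $g_X$.
\item[(c)] $X$ is projective, $K_X^2=c^2$, $\chi(\cO_X)=(c^2-\tau)/8$, and $h^0(X,mK_X)=N(m)$ for all $m\ge2$.
\end{enumerate}
\end{thm}

On a minimal surface of general type, Yamabe metrics whose constants tend to $\sigma(M)$ satisfy (i) and (ii) after scaling. So every such maximizing sequence with bounded Sobolev constant subconverges to a K\"ahler--Einstein orbifold. The constant $\Lambda$ is arbitrary. Singular points arise from surfaces with $(-2)$-curves \cite{L1}, and disconnected limits from connected sums \cite{IL}. Some non-collapsing hypothesis is needed for a compact limit, as products of degenerating hyperbolic surfaces show. We do not describe the topology of $M\setminus\Omega_i$.

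The main difficulty is that curvature, and the holonomy of the determinant line bundle, might hide on sets of vanishing capacity. The limit could then have cone singularities along curves, or fail to be Einstein. We deal with this by using all powers of the line bundle at once. Their Dirac operators give a lower Ricci bound for the limit of the associated \emph{circle bundles}. That five-dimensional limit carries an $SU(2)$-structure, for which we prove an $\e$-regularity theorem. Finally we compare the indices of the Dirac operators with the Riemann--Roch formula on the limit. This excludes loss of volume and the remaining cone singularities.

Several ideas are borrowed. Clifford multiplication of a one-form by a harmonic spinor is used for Hessian estimates in \cite{BX}. Limits defined by eigenfunctions go back to Kasue--Kumura \cite{KK}. Convergence of pluricanonical or anticanonical sections is central in Tian \cite{Tian} and Donaldson--Sun \cite{DonSun}. The graph identity in Section~\ref{sec5} is due to Schoen--Yau \cite{SY2}.

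\section{Regularization using monopoles}\label{sec2}

From now on $g_i$ satisfies (i)--(iii). We usually omit the index $i$, and we pass to subsequences without comment. Constants $C$ do not depend on $i$. A sequence of sections is \emph{controlled} if it is bounded in $L^\infty\cap W^{1,2}$. We write $a\approx b$ if $\|a-b\|_{L^2}\to0$. On functions, $\Delta=-\nabla^*\nabla$.

By (iii) the heat kernel is at most $Ct^{-2}$ for $t\le1$. Let $T=\nabla^*\nabla+W$, with $W\ge0$, act on a Hermitian bundle of rank at most two. Kato's inequality gives $|e^{-tT}\xi|\le e^{t\Delta}|\xi|$. Hence the spectral subspace of $T$ for $[0,\lambda]$ has dimension at most $C(1+\lambda)^2$, and its elements satisfy
\begin{equation}\label{sup}
\|\xi\|_{L^\infty}\le C(1+\lambda)\|\xi\|_{L^2}.
\end{equation}
Also, if $|s|+|\nabla^*\nabla s|\le C$, then integrating $\frac12\Delta|s|^2=|\nabla s|^2-\la\nabla^*\nabla s,s\ra$ against $u^2$ gives
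\begin{equation}\label{form}
\int|\nabla s|^2u^2\le C\|u\|_{W^{1,2}}^2 .
\end{equation}

Let $S^\pm$ be the spinor bundles and $L=(\det S^+)^{-1}$. A monopole consists of a connection on $L$, with curvature $-\ii\,\omega$, and a section $\Phi$ of $S^+$ such that
\begin{equation}\label{SW}
D\Phi=0,\qquad \ii\,\omega^+\cdot{}=4\,\Phi\otimes\Phi^*-2|\Phi|^2\,\mathrm{Id}.
\end{equation}
In particular $|\omega^+|^2=2|\Phi|^4$. With this normalization, a K\"ahler metric with $\Ric=-g$ gives a solution in which $L$ is the canonical bundle, $\omega$ is the K\"ahler form and $\Phi=1$. For $m\in\mathbb Z$ put $S^\pm_m=S^\pm\otimes L^m$. The Dirac operator on $S_m^+$ has index $((2m-1)^2c^2-\tau)/8=N(m)$. The Lichnerowicz formula on $S^\pm_m$ reads
\begin{equation}\label{Lich}
D^2=T-1-(m-\tfrac12)\ii\,\omega\cdot{},\qquad T=\nabla^*\nabla+\tfrac14(R+4).
\end{equation}
The first lemma is LeBrun's computation, with the error terms kept.

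\begin{lma}\label{mono}
For every metric on $M$, a monopole satisfies
\begin{equation}\label{identity}
\int\Big(4|\nabla\Phi|^2+(R+4)|\Phi|^2+2(1-|\Phi|^2)^2+|\omega^-|^2\Big)=2(\Vol-V_{\min}).
\end{equation}
For the metrics $g_i$ we have $|\Phi|\le1$ and
\[
|\Phi|\approx1,\qquad \nabla\Phi\approx0,\qquad \sqrt{R+4}\,\Phi\approx0,\qquad\omega^-\approx0 .
\]
\end{lma}
\begin{proof}
By \eqref{SW} and \eqref{Lich}, $\nabla^*\nabla\Phi+(\frac14R+|\Phi|^2)\Phi=0$. Integrate this against $\Phi$ and use $4\pi^2c^2=\int(2|\Phi|^4-|\omega^-|^2)$ to get \eqref{identity}. The bound $|\Phi|\le1$ follows from (i) and the maximum principle.
\end{proof}

Put $\|\xi\|_T^2=\int(\la T\xi,\xi\ra+|\xi|^2)$. On $S_m^+$ only the bounded form $\omega^+$ acts. On $S_m^-$ only $\omega^-$ acts, and (iii) gives
\begin{equation}\label{small}
\int|\omega^-||\xi|^2\le\|\omega^-\|_{L^2}\|\xi\|_{L^4}^2\le o(1)\|\xi\|_T^2 .
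\end{equation}
So, for fixed $m$ and large $i$, $\|\cdot\|_T$ is uniformly equivalent to the graph norm of $D$.

The next lemma replaces the derivative of an eigensection, which may be unbounded, by a controlled spinor.

\begin{lma}\label{approx}
Fix $m\in\mathbb Z$. Let $s$ be eigensections of $\nabla^*\nabla$ on $L^m$ with $\|s\|_{L^2}=1$ and eigenvalues tending to $\lambda<\infty$. Then $\|D(s\Phi)\|_{L^2}^2\to\lambda-2m$, so that $\lambda\ge2m$. Moreover there are controlled sections $\psi$ of $S_m^-$ with
\[
\psi\approx\nabla s\cdot\Phi,\qquad D\psi\approx(\lambda-2m)s\Phi .
\]
\end{lma}
\begin{proof}
Put $\xi=s\Phi$ and $\lambda'=\lambda-2m$. By \eqref{sup} and Lemma~\ref{mono}, $\|\xi\|_T\le C$. For any section $\eta$ of $S_m^+$,
\[
\int\la\nabla\xi,\nabla\eta\ra=\int\big\la\nabla s,\nabla\la\eta,\Phi\ra\big\ra+O\Big(\int|\nabla\Phi|\big(|\nabla\eta|+|\nabla s||\eta|\big)\Big).
\]
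By \eqref{form} the error is $o(1)\|\eta\|_T$. So is $\int(R+4)\la\xi,\eta\ra$, by Lemma~\ref{mono}. Since $\ii\,\omega\cdot\Phi=2|\Phi|^2\Phi$, formula \eqref{Lich} gives
\[
\Big|\int\la(D^2-\lambda')\xi,\eta\ra\Big|\le o(1)\|\eta\|_T .
\]
Taking $\eta=\xi$ proves the first claim.

Let $\xi'$ be the projection of $\xi$ to the spectral subspace of $D^2$ for $[\lambda'-1,\lambda'+1]$. By the spectral theorem, $\xi-\xi'$ and $(D^2-\lambda')\xi'$ tend to zero in the graph norm of $D$. Hence $\psi'=D\xi'$ satisfies
\[
\psi'\approx D\xi=\nabla s\cdot\Phi,\quad D\psi'\approx\lambda's\Phi,\quad (D^2-\lambda')\psi'\approx0,\quad\|\psi'\|_T\le C.
\]
By \eqref{Lich} and \eqref{small}, $(T-1-\lambda')\psi'$ tends to zero in the norm dual to $\|\cdot\|_T$. Let $\psi$ be the projection of $\psi'$ to the spectral subspace of $T$ for $[0,\lambda'+2]$. Then $\|\psi-\psi'\|_T\to0$, and $\psi$ is bounded by \eqref{sup}.
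\end{proof}

We may assume that, for all $m$ and $k$, the $k$-th eigenvalue of $\nabla^*\nabla$ on $L^m$ converges in $[0,\infty]$.

\begin{lma}\label{count}
For $m\ge2$, exactly $N(m)$ eigenvalues of $\nabla^*\nabla$ on $L^m$ converge to $2m$.
\end{lma}
\begin{proof}
We first show that $T\ge2m-1-o(1)$ on $S_m^-$. Let $\xi$ be a normalized lowest eigensection. We may assume that its eigenvalue is bounded, so that $\xi$ is controlled. As a skew endomorphism $\omega^+$ has norm at most one, and $\nabla\omega^+\approx0$. Integrating by parts,
\[
\int|\nabla\xi|^2\ge\Big|\int\sum_{a,b}\omega^+_{ab}\la\nabla_a\xi,\nabla_b\xi\ra\Big|
=\Big|\int\sum_{a<b}\omega^+_{ab}\la[\nabla_a,\nabla_b]\xi,\xi\ra\Big|+o(1).
\]
The curvature of $S^-_m$ is $-(m-\frac12)\ii\,\omega$ plus the Riemannian part. The first term contributes $2m-1+o(1)$. The Riemannian part contributes a multiple of $\int\Rm(\omega^+,\beta)$, where $\beta$ is the controlled anti-self-dual form which is quadratic in $\xi$. On the other hand,
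\[
\int\sum_{a<b}\beta_{ab}\la[\nabla_a,\nabla_b]\Phi,\Phi\ra\to0
\]
by integration by parts. This integral is a non-zero multiple of $\int\Rm(\beta,\omega^+)$ plus a multiple of $\int|\Phi|^2\la\beta,\omega^-\ra$. So $\int\Rm(\omega^+,\beta)\to0$, and the bound for $T$ follows.

By \eqref{Lich} and \eqref{small}, $D^2\ge2m-2-o(1)\ge1$ on $S_m^-$. Thus $\ker D$ on $S^+_m$ has dimension $N(m)$, and the other eigenvalues of $D^2$ are at least one. If orthonormal eigensections $s_j$ have eigenvalues tending to $2m$, then by Lemma~\ref{approx} the $s_j\Phi$ approach $\ker D$. They are asymptotically orthonormal, so there are at most $N(m)$ of them.

Conversely, let $\xi\in\ker D$ be normalized. It is controlled, by \eqref{Lich} and Kato's inequality. The sections $s'=\la\xi,\Phi\ra$ of $L^m$ and $s''=\xi\wedge\Phi$ of $L^{m-1}$ satisfy $|s'|^2+|s''|^2=|\Phi|^2|\xi|^2$ and $\|\nabla s'\|_{L^2}\le\|\nabla\xi\|_{L^2}+o(1)$. By \eqref{SW} and \eqref{Lich},
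\[
0\ge\big(\|\nabla s'\|_{L^2}^2-2m\|s'\|_{L^2}^2\big)+2(m-1)\|s''\|_{L^2}^2-o(1).
\]
The bracket is at least $-o(1)$ by Lemma~\ref{approx}. So $s''\approx0$, and $s'$ approaches the span of the eigensections whose eigenvalues tend to $2m$. Since $\xi\mapsto s'$ is asymptotically isometric, there are at least $N(m)$ of these.
\end{proof}

\section{The limit of the circle bundles}\label{sec3}

Let $P_i$ be the unit circle bundle of $L^{-1}$, with connection form $\alpha$, so that $d\alpha=\omega$. Give it the metric $h=g_i+\alpha^2$, and let $\p_\theta$ generate the circle action. Sections of $L^m$ are functions on $P_i$ of weight $m$. An eigensection with eigenvalue $\lambda$ is an eigenfunction on $P_i$ with eigenvalue $\lambda+m^2$. So the heat kernel of $P_i$ is at most $Ct^{-5/2}$ for $t\le1$. We choose an orthonormal basis $\vp_k$ of real eigenfunctions on $P_i$, with increasing eigenvalues $\lambda_k$, made of real and imaginary parts of eigensections. Then
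\begin{equation}\label{weyl}
\|\vp_k\|_{L^\infty}\le C(1+\lambda_k)^{5/4},\qquad 1+\lambda_k\ge C^{-1}k^{2/5}.
\end{equation}

The section $\Phi\otimes\Phi$ of $\operatorname{Sym}^2S^+\cong\Lambda^+_{\mathbb C}\otimes L^{-1}$ defines a horizontal complex two-form $\Psi$ on $P_i$, of weight $-1$. We normalize it so that $\omega^+$, $\operatorname{Re}\Psi$ and $\operatorname{Im}\Psi$ are orthogonal and of equal length. Put
\[
\Theta=(h,\alpha,\omega^+,\Psi).
\]
Where $|\Phi|=1$, the components of $\Theta$ in an orthonormal frame lie in a fixed $O(5)$-orbit $\cO$, whose stabilizer is $SU(2)$. Let $\hat\nabla$ be the connection which makes $\alpha$ parallel and which is pulled back from $M$ on the horizontal bundle. By Lemma~\ref{mono}, $\hat\nabla\omega^+\approx0$ and $\hat\nabla\Psi\approx-\ii\,\alpha\otimes\Psi$. The difference between $\hat\nabla$ and the Levi-Civita connection of $h$ is bilinear in $\alpha$ and $\omega$. Replacing $\omega$ by $\omega^+$ in this difference, we get
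\begin{equation}\label{torsion}
\nabla\Theta\approx\cB(\Theta)
\end{equation}
for a universal equivariant polynomial map $\cB$.

We need one algebraic fact. Let $\cA$ be a $\mathfrak{gl}_5$-valued two-form on $\R^5$ which satisfies the first Bianchi identity, and let $\Theta_0\in\cO$. If $\cA\cdot\Theta_0=0$, then $\cA$ is a curvature tensor with values in $\mathfrak{su}(2)$, so its Ricci contraction vanishes. Hence there is a linear map $\mathcal L_{\Theta_0}$ such that, for all such $\cA$,
\begin{equation}\label{alg}
\Ric(\cA)=\mathcal L_{\Theta_0}(\cA\cdot\Theta_0).
\end{equation}
After averaging over $SU(2)$, it depends smoothly and equivariantly on $\Theta_0$.

\begin{lma}\label{Y}
If $\lambda_k$ is bounded, there are controlled one-forms $Y_k$ on $P_i$ with
\[
Y_k\approx d\vp_k,\qquad dY_k\approx0,\qquad \dv Y_k\approx\Delta\vp_k .
\]
\end{lma}
\begin{proof}
It is enough to treat $\vp=\operatorname{Re}s$, with $s$ as in Lemma~\ref{approx}. Write $\dot\vp=\p_\theta\vp$. Let $d^H$, $\delta^H$ and $D$ denote the horizontal operators. Let $\psi$ be the average of the spinors given by Lemma~\ref{approx} for $s$ and $\bar s$, as a section of the pull-back of $S^-$. Then $\psi\approx d^H\vp\cdot\Phi$ and
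\[
D\psi\approx(\lambda\vp+2\ii\,\dot\vp)\Phi\approx(\lambda\vp-\dot\vp\,\omega^+)\cdot\Phi .
\]
Define a horizontal one-form by $a_0(Z)=\operatorname{Re}\la\psi,Z\cdot\Phi\ra$. Since $S^-$ has real rank four, $a_0\cdot\Phi=|\Phi|^2\psi$. Applying $D$ gives
\[
\big((d^Ha_0+\dot\vp\,\omega)^++\delta^Ha_0-\lambda\vp\big)\cdot\Phi\approx0 .
\]
For a real self-dual form $\beta$ and a real number $b$ we have $|(\beta+b)\cdot\Phi|^2=(2|\beta|^2+b^2)|\Phi|^2$. So $a=|\Phi|^2a_0$ satisfies
\[
(d^Ha+\dot\vp\,\omega)^+\approx0,\qquad \delta^Ha\approx\lambda\vp .
\]
Also $a\approx d^H\vp$, because $(1-|\Phi|^2)\nabla s\approx0$ by \eqref{form}.

Put $Y=a+\dot\vp\,\alpha$. It is controlled, $Y\approx d\vp$, and $\dv Y\approx-(\lambda+m^2)\vp$. Only the weights $\pm m$ occur in $Y-d\vp$, so $\iota_{\p_\theta}dY=\mathcal L_{\p_\theta}(Y-d\vp)\approx0$. The horizontal part of $dY$ is $\beta=d^Ha+\dot\vp\,\omega$, and $\beta^+\approx0$. Finally, up to sign, $\int(|\beta^+|^2-|\beta^-|^2)$ equals
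\[
\int\alpha\wedge dY\wedge dY=\int\omega\wedge Y\wedge dY=\int\omega^+\wedge d\vp\wedge dY+o(1).
\]
This tends to zero after an integration by parts, since $d\omega^+\approx0$. So $dY\approx0$.
\end{proof}

\begin{lma}\label{boch}
There is a universal constant $C_0$ with the following property. Let $f$ be a fixed finite linear combination of eigenfunctions with bounded eigenvalues, and let $u\ge0$ satisfy $|u|+|\Delta u|\le C$. Then
\[
\int_{P_i}\Big(\tfrac12|\nabla f|^2\Delta u-u\la\nabla f,\nabla\Delta f\ra\Big)\ge\int_{P_i}u\Big(\tfrac15(\Delta f)^2-C_0|\nabla f|^2\Big)-o(1).
\]
\end{lma}
\begin{proof}
Let $Y$ be the corresponding combination of the $Y_k$. Let $\zeta\in[0,1]$ be a smooth function of $|\Phi|$ which is $0$ for $|\Phi|\le\frac12$ and $1$ for $|\Phi|\ge\frac34$. Put $\tilde u=\zeta u$. Then $\tilde u-u\to0$ in $W^{1,2}$, by Lemma~\ref{mono} and the analogue of \eqref{form} on $P_i$.

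Apply \eqref{alg} to $\Theta$ with its last two entries divided by $|\Phi|^2$. This gives $\tilde u\Ric(Y,Y)=\la\Rm\cdot\Theta,Z\ra$ for a controlled tensor $Z$, with $|Z|$ at most a universal multiple of $\tilde u|Y|^2$. Now $\Rm\cdot\Theta$ is the alternation of $\nabla\nabla\Theta$. Integrate by parts, replace $\nabla\Theta$ by $\cB(\Theta)$, integrate back, and use \eqref{torsion} once more. We obtain
\[
\Big|\int\tilde u\Ric(Y,Y)\Big|\le C_0\int\tilde u|Y|^2+o(1).
\]
The Weitzenb\"ock formula says
\[
\int\la\nabla Y,\nabla(\tilde uY)\ra+\tilde u\Ric(Y,Y)=\int\la dY,d(\tilde uY)\ra+\dv Y\dv(\tilde uY).
\]
By Lemma~\ref{Y} the right side is $-\int u\la\nabla f,\nabla\Delta f\ra+o(1)$. The first term on the left is $\int(\tilde u|\nabla Y|^2-\frac12|\nabla f|^2\Delta u)+o(1)$. Now use $|\nabla Y|^2\ge\frac15(\dv Y)^2$.
\end{proof}

We now construct the limit. Let $I$ be the set of $k$ for which $\lambda_k$ has a finite limit, again denoted $\lambda_k$. By \eqref{weyl}, $\Xi_i=(\vp_k)_{k\in I}$ maps $P_i$ into a fixed compact product of intervals. We may assume that the images of the volume measures converge to a measure $\mu$. Let $P$ be its support, and write $\vp_k$ also for the coordinate functions on $P$. We may assume that the circle acts on the $\vp_k$ by fixed matrices. Then it acts on $(P,\mu)$.

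A \emph{cylinder function} is a smooth function $F$ of finitely many coordinates. Since $F\circ\Xi_i$ is bounded in $W^{1,2}$, its Fourier tails are uniformly small. So Parseval's identity passes to the limit, and the $\vp_k$ form an orthonormal basis of $L^2(\mu)$. Define $\Delta\vp_k=-\lambda_k\vp_k$ on $P$, and let $\cE$ be the associated quadratic form.

A bounded sequence $f_i\in L^2(P_i)$ \emph{converges weakly} if its Fourier coefficients converge, and \emph{strongly} if its norms converge to the norm of the limit as well. Strong convergence means that $f_i$ and its limit are approximated in $L^2$ by the same cylinder functions. Hence the joint distributions of strongly convergent sequences converge. The product of a weakly convergent sequence and a uniformly bounded, strongly convergent one converges weakly. By \eqref{weyl}, a sequence which is bounded in $W^{1,2}$ subconverges strongly to a function of finite energy, and the heat flows converge. In particular $e^{t\Delta}$ is Markov on $P$. Its kernel $\sum e^{-\lambda_kt}\vp_k(x)\vp_k(y)$ is continuous.

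\begin{prop}\label{rcd}
With the intrinsic distance of $\cE$, the space $P$ is a finite disjoint union of compact $\RCD(-C_0,5)$ spaces, and $\cE$ is the Dirichlet form of this distance. The circle acts on each component by isometries.
\end{prop}
\begin{proof}
The controlled functions $\la Y_k,Y_l\ra$ converge strongly to bounded functions $\gamma_{kl}$, and $\la\nabla\vp_k,\nabla\vp_l\ra-\la Y_k,Y_l\ra\to0$ in $L^1$. Test the chain rule on $P_i$ against eigenfunctions and pass to the limit. For a cylinder function $F$ this gives
\[
\Delta F=-\sum\lambda_k\vp_kF_k+\sum\gamma_{kl}F_{kl},\qquad \Gamma(F)=\sum\gamma_{kl}F_kF_l,
\]
where $\Gamma$ is the carr\'e du champ. Cylinder functions form a core, so $\cE$ is regular and strongly local. The kernel of $\Delta$ is a finite-dimensional algebra of continuous functions. So $P$ splits into finitely many open and closed pieces. Each is invariant under the circle and has a spectral gap. We work on one piece.

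Apply Lemma~\ref{boch} with $u=e^{t\Delta}u_0$, where $u_0\ge0$ is bounded, and pass to the limit. By density, the weak Bochner inequality $\mathrm{BE}(-C_0,5)$ holds. It implies \cite[Section 2]{AGS}
\[
\Gamma(e^{t\Delta}f)+t(\Delta e^{t\Delta}f)^2\le Ce^{t\Delta}\Gamma(f),\qquad t\le1 .
\]
If $\Gamma(f)\le1$ and $\int f=0$, it follows that $\|e^{t\Delta}f-f\|_{L^\infty}\le C\sqrt t$. Also $\|f\|_{L^2}\le C$ by the spectral gap. For fixed $t$ the functions $e^{t\Delta}f$ are precompact in $C^0$. So all such $f$ have continuous representatives, and these are bounded and equicontinuous. The intrinsic distance is therefore finite and continuous. It separates points, because each $\vp_k$ is Lipschitz. So it induces the topology of $P$. By \cite[Theorem 1.1 and Section 3]{AGS} the space is $\RCD(-C_0,\infty)$, with $\cE$ twice its Cheeger energy. The dimension bound follows from $\mathrm{BE}(-C_0,5)$ by \cite{EKS,AMS}. The circle preserves $\cE$, and hence the distance.
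\end{proof}

Let $H_m$ be the space of functions of weight $m$ on $P$ with $-\Delta s=(m^2+2m)s$. It is the direct sum of the corresponding spaces $H_m(P')$ on the components $P'$. By Lemma~\ref{count},
\begin{equation}\label{dimH}
\dim H_m=N(m)\qquad(m\ge2).
\end{equation}
Call a component \emph{thick} if $\mu=\kappa\cH^5$ on it for a constant $\kappa>0$.

\begin{lma}\label{thin}
If $P'$ is not thick, then $\dim H_m(P')=o(m^2)$.
\end{lma}
\begin{proof}
Let $\rho_m=\sum|s_j|^2$ for an orthonormal basis of $H_m(P')$. Kato's inequality passes to the limit and gives $|s|\le e^{2mt}e^{t\Delta}|s|$ for $s\in H_m$. The function $|s|$ is invariant, so the heat kernel bound on $M$ gives $\rho_m\le Cm^2$. Suppose the conclusion fails. By Fatou's lemma, $\limsup m^{-2}\rho_m(p)>0$ on a set of positive measure.

Fix such a point $p$. There is a Lipschitz function $s_0$ of weight $m_0\ne0$ with $s_0(p)\neq0$. So for each $y$ there is $\theta_0$ with $d(p,e^{\ii\theta}y)\ge C_p^{-1}|\sin(m_0\theta+\theta_0)|$. By \cite{JLZ}, the heat kernel at time $r^2\le 1$ is at most $C\mu(B_r(p))^{-1}e^{-d(p,y)^2/5r^2}$. Its average over the orbit of $y$ is thus at most $C_pr/\mu(B_r(p))$. Take $r=m^{-1/2}$ and use $|s|^2\le e^4e^{r^2\Delta}|s|^2$. We get $\rho_m(p)\le C_pr/\mu(B_r(p))$, and hence
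\[
\liminf_{r\to0}r^{-5}\mu(B_r(p))<\infty .
\]
So the five-dimensional density is finite on a set of positive measure, and $P'$ has essential dimension five \cite{DPG,BS}. Honda \cite{Honda} proved that on a compact $\RCD(K,5)$ space of essential dimension five, the measure is a constant multiple of $\cH^5$. So $P'$ is thick.
\end{proof}

\section{Regularity of the limit}\label{sec4}

In this section $P$ denotes one thick component. We use the calculus of \cite{Gigli}. Functions in the domain of $\Delta$ have a symmetric Hessian in $L^2$, which is given by the Koszul formula and satisfies Bochner's inequality. Also $\tr\Hess=\Delta$, by \cite{Han}. We use freely the Poincar\'e inequality, Moser's estimates, the gradient estimate for harmonic functions, and cut-off functions with bounded gradient and Laplacian.

\begin{lma}\label{tensor}
There is a tensor field $\Theta=(h,\alpha,\omega,\Psi)$ on $P$, almost everywhere of type $\cO$, with the following properties.
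\begin{enumerate}
\item[(a)] If $u_1,u_2$ are Lipschitz and in the domain of $\Delta$, the components of $\Theta$ on $\nabla u_1,\nabla u_2$ lie in $W^{1,2}$. Their derivatives are given by the Leibniz rule with $\nabla\Theta=\cB(\Theta)$.
\item[(b)] $\p_\theta u=\alpha(\nabla u)$ for Lipschitz $u$, and $\Psi$ has weight $-1$.
\item[(c)] $\int_P(\alpha\wedge\omega^2)(\nabla u_1,\dots,\nabla u_5)\,d\mu=0$ for all Lipschitz $u_1,\dots,u_5$.
\end{enumerate}
\end{lma}
\begin{proof}
On $P_i$, the components of $\Theta$ and $\cB(\Theta)$ on the $Y_k$ are controlled, so they converge strongly. Their joint distributions converge, and $|\Phi|\approx1$. So at almost every point of $P$ the limits are the components of some $\Theta_0\in\cO$, and of $\cB(\Theta_0)$, on vectors $v_k\in\R^5$ with $\la v_k,v_l\ra=\gamma_{kl}$. The matrix $(\gamma_{kl})$ has rank five. Hence $\nabla\vp_k\mapsto v_k$ is an isometry from the tangent space onto $\R^5$. This defines $\Theta$.

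If controlled functions $f_i$ converge to $f$, then integration by parts and Lemma~\ref{Y} show that $Y_k(f_i)$ converges weakly to $\la\nabla\vp_k,\nabla f\ra$. Since $dY_k\approx0$,
\[
2\la\nabla_{Y_j}Y_k,Y_l\ra\approx Y_j\la Y_k,Y_l\ra+Y_l\la Y_k,Y_j\ra-Y_k\la Y_j,Y_l\ra .
\]
So $\la\nabla_{Y_j}Y_k,Y_l\ra$ converges weakly to $\Hess\vp_k(\nabla\vp_j,\nabla\vp_l)$. Now write the Leibniz rule for the components of $\Theta$ on $P_i$, and multiply it by the Gram determinant of any five of the $Y_k$. By Cramer's rule we can expand each $\nabla_{Y_j}Y_k$ in these five fields. Every term is then a weakly convergent sequence times bounded strongly convergent ones, so the identity passes to the limit. Almost everywhere one of the Gram determinants has a non-zero limit. This proves (a) for eigenfunctions.

Part (b) for eigenfunctions passes directly to the limit. So does (c), because $\int Y_{k_1}\wedge\dots\wedge Y_{k_5}\to0$ by Lemma~\ref{Y} and Stokes' theorem. The general case follows by approximating $u$ by $e^{t\Delta}u$, whose eigenfunction expansion converges in the Lipschitz norm.
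\end{proof}

For a harmonic map $y:B_r(p)\to\R^5$, put $\gamma^{ab}=\la\nabla y^a,\nabla y^b\ra$ and define the \emph{excess}
\[
\e(y,B_r(p))=\fint_{B_r(p)}|\gamma-\mathrm{Id}|+r^{1/2}.
\]

\begin{lma}\label{decay}
There are $\vartheta,\e_0>0$ such that, if $\e=\e(y,B_r(p))\le\e_0$, then there is a symmetric matrix $G$ with $|G-\mathrm{Id}|\le C\e$ and $\e(G^{-1/2}y,B_{\vartheta r}(p))\le\e/2$.
\end{lma}
\begin{proof}
Rescale so that the radius is a large fixed number, and normalize the measure. Then the Ricci lower bound is $-C\e^4$ and $|\nabla\Theta|\le C\e^2$. We shrink the ball a bounded number of times, ending with $B_2$. Write $H=\Hess y$.

\emph{Step 1: an $L^q$ estimate.} For a unit vector $e\in\R^5$, Bochner's inequality gives
\[
\tfrac12\Delta\gamma(e,e)\ge|\Hess\la y,e\ra|^2-C\e^4\gamma(e,e).
\]
The mean value inequality and integration against a cut-off give
\begin{equation}\label{energy}
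\gamma\le(1+C\e)\mathrm{Id},\qquad\int|H|^2\le C\e .
\end{equation}
So for suitable $C$ the function $v=1+C\e-\gamma(e,e)$ satisfies $v\ge\e$, $\Delta v\le Cv$ and $\int v\le C\e$. The weak Harnack inequality gives $\|v\|_{L^b}\le C\e$ for some $b>1$. For small $\beta>0$, the Caccioppoli inequality gives $\int v^{-1-\beta}|\nabla v|^2\le C\e^{1-\beta}$. By H\"older's inequality, $\|\nabla\gamma\|_{L^q}\le C\e$ for $q>1$ close to $1$.

Where $\gamma\ge\frac12\mathrm{Id}$, the Koszul formula gives $|H|\le C|\nabla\gamma|$. The remaining set has measure at most $C\e^b$. By \eqref{energy}, the integral of $|H|^q$ over it is at most $C\e^{q/2+b(1-q/2)}$. For $q\le2b/(b+1)$ we conclude that $\|H\|_{L^q}\le C\e$.

Let $f$ be the array of components of $\Theta$ on the $\nabla y^a$. Its first block is $\gamma$. We have $|f|\le C$, $|\nabla f|\le C(|H|+\e^2)$ and $\operatorname{dist}(f,\cO)\le C|\gamma-\mathrm{Id}|$. By the Poincar\'e inequality there is $\Theta_0\in\cO$ with $\|f-\Theta_0\|_{L^q}\le C\e$. Hence $\|f-\Theta_0\|_{L^2}\le C\e^{q/2}$, and by \eqref{energy}
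\begin{equation}\label{quad}
\int|f-\Theta_0||H|\le C\e^{1+\varsigma},\qquad\varsigma=\tfrac{q-1}2>0 .
\end{equation}

\emph{Step 2: $\gamma$ is almost harmonic.} Write $\p_j=\la\nabla y^j,\nabla\cdot\ra$. Let $H_j$ be the matrix with entries $(H_j)^a_l=\Hess y^a(\nabla y^j,\nabla y^l)$. The tangent spaces have dimension five, so $\sum_l\nabla y^l\otimes\nabla y^l$ differs from the identity by at most $C|\gamma-\mathrm{Id}|$. Lemma~\ref{tensor}(a) therefore gives
\[
\p_jf=H_j\cdot\Theta_0+O\big(|f-\Theta_0||H|+\e^2\big).
\]
Let $\eta$ be a cut-off function supported in $B_2$ and equal to one on $B_1$. The fields $\nabla y^j$ are divergence free, and $|\p_j\p_k\eta-\p_k\p_j\eta|\le C|H|$. Integrating by parts,
\[
\Big|\int\p_j\eta\,\p_kf-\p_k\eta\,\p_jf\Big|\le C\int|f-\Theta_0||H| .
\]
By \eqref{quad}, the constant matrices $\cA_{jk}=\int(\p_j\eta\,H_k-\p_k\eta\,H_j)$ satisfy $|\cA\cdot\Theta_0|\le C\e^{1+\varsigma}$. They satisfy the first Bianchi identity, because the Hessian is symmetric. So $|\Ric(\cA)|\le C\e^{1+\varsigma}$ by \eqref{alg}. Using $\tr\Hess y^a=0$ and \eqref{quad}, the trace of $\Ric(\cA)$ is, up to sign,
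\[
\sum_{j,k}(\cA_{jk})^k_j=\frac12\int\la\nabla\eta,\nabla\tr\gamma\ra+O(\e^{1+\varsigma}).
\]
The matrix-valued measure $\Delta\gamma+C\e^4\,\mathrm{Id}$ is non-negative. It follows that the total variation of $\Delta\gamma$ on $B_1$ is at most $C\e^{1+\varsigma}$.

\emph{Step 3: decay.} Let $\tilde\gamma$ be the harmonic replacement of $\gamma$ on $B_1$. Solutions of the Dirichlet problem with bounded right side are bounded. By duality, $\|\gamma-\tilde\gamma\|_{L^1}\le C\e^{1+\varsigma}$. So $|\tilde\gamma-\mathrm{Id}|+|\nabla\tilde\gamma|\le C\e$ on $B_{1/2}$. With $G=\tilde\gamma(p)$, the new excess is at most
\[
C\vartheta^{1/2}\e+C\vartheta^{-5}\e^{1+\varsigma}.
\]
Choose $\vartheta$ first, and then $\e_0$.
\end{proof}

\begin{prop}\label{epsreg}
There is $\delta>0$ such that, if $r\le\delta$ and $B_r(p)$ is $\delta r$-close to a Euclidean five-ball in the Gromov--Hausdorff sense, then $B_{\delta r}(p)$ is a smooth Riemannian manifold and $\Theta$ is smooth on it. All derivatives are bounded in a scale-invariant way.
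\end{prop}
\begin{proof}
On a non-collapsed $\RCD$ space, a small ball which is close to Euclidean contains a ball carrying a harmonic map of small excess. Conversely, such a map is a Gromov--Hausdorff approximation on a smaller ball \cite[Section 3]{BNS}. Take such a map $y$ and iterate Lemma~\ref{decay} at every nearby point. The excess decays like a power of the radius. By Campanato's criterion and Step 1, $\gamma$ and $f$ are H\"older continuous, and $\gamma$ is close to the identity.

At each point $x$, the map $\gamma(x)^{-1/2}y$ is then an $o(s)$-approximation from $B_s(x)$ to a Euclidean ball, uniformly in $x$. So $y$ is open and locally bi-Lipschitz, and it identifies the distance locally with that of the Riemannian metric $\gamma^{-1}$. In this harmonic chart, the metric and $\Theta$ lie in $C^0\cap W^{1,2}$, and $\nabla\Theta=\cB(\Theta)$.

The curvature is a distribution in $W^{-1,2}+L^1$, which can be multiplied by functions in $C^0\cap W^{1,2}$. Differentiating $\nabla\Theta=\cB(\Theta)$ and using \eqref{alg}, we find that $\Ric$ is a smooth algebraic function of $\Theta$. So the metric is a H\"older continuous weak solution of an elliptic system with quadratic growth in the gradient. Standard regularity theory \cite{Giaquinta}, alternated with the equation for $\Theta$, gives smoothness and the bounds.
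\end{proof}

Thus the set of points of $P$ with Euclidean tangent cone is open and smooth. There $\nabla\Theta=\cB(\Theta)$ has the following meaning. The field $\p_\theta$ is a unit Killing field dual to $\alpha$, with $d\alpha=\omega$. The local quotients are K\"ahler, with K\"ahler form $\omega$. The form $\Psi$ is a parallel unit section of $K\otimes L^{-1}$, where $K$ is their canonical bundle. In particular the local quotients satisfy $\Ric=-g$.

\begin{prop}\label{orbifold}
The quotient $X'=P/S^1$ is a compact K\"ahler orbifold with $\Ric=-g$, possibly with orbifold curves. The generic orbit is free. If $K_{\rm orb}$ is the orbifold canonical bundle, then $H_m(P)\cong H^0(X',K_{\rm orb}^m)$.
\end{prop}
\begin{proof}
A \emph{blow-up} is a pointed limit of $(P,r_j^{-1}d,p_j)$ with $r_j\to0$. Tangent cones of blow-ups are again blow-ups, and they are metric cones \cite{DPG}. By Proposition~\ref{epsreg} the convergence is smooth on the regular set of a blow-up. That set carries a parallel $SU(2)$-structure, so it is oriented and Ricci-flat.

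\emph{Step 1: a blow-up $\R^2\times C(\Sigma)$, where $C(\Sigma)$ is a metric cone, is Euclidean.} First, a half-space is not a blow-up. Suppose it is, with base point on the boundary. Choose Lipschitz maps $G_j:B_2(p_j)\to\R^5$ which are uniformly close to the Gromov--Hausdorff approximations, and which realize the smooth convergence near an interior point of the unit ball. Let $\nu_+$ be a five-form of integral one supported near that point. Let $\nu_-$ be one supported in the opposite open half-ball. Then $\nu_+-\nu_-$ has a primitive with compact support in the unit ball, so $\int G_j^*(\nu_+-\nu_-)=0$ by Lemma~\ref{tensor}(c). But $G_j^*\nu_-=0$ and $\int G_j^*\nu_+=\pm1$.

Next, the product of $\R^3$ with a cone of angle less than $2\pi$ is not a blow-up. Its holonomy is a non-trivial rotation of one plane, which does not lie in a conjugate of $SU(2)$.

So $\R^2\times C(\Sigma)$ is smooth away from its axis. Then $\Sigma$ is an oriented closed surface of curvature one, that is, the round sphere.

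\emph{Step 2: there are finitely many singular orbits.} Consider a tangent cone at a point $p$, with vertex $o$ and radial function $r$. The rescaled circle actions converge to an isometric flow $\phi_t$. On the regular set it is generated by a parallel unit field, and $\Hess r^2$ is twice the metric. So $\frac{d^2}{dt^2}r^2(\phi_tx)=2$ there. By continuity $r(\phi_to)=|t|$. Hence $p$ is not fixed by the circle, and the orbit of $o$ is a line. By the splitting theorem and Step 1, the cone is smooth away from this line. Being Ricci-flat, it is $\R\times(\R^4/\Gamma)$ for a finite group $\Gamma$ acting freely on $S^3$.

Suppose singular points $p_j$ on other orbits converge to $p$. Move each along its orbit so that $d(p_j,p)$ is the distance from $p_j$ to the orbit of $p$, and rescale by this distance. The $p_j$ converge to a point off the line, which is regular. This contradicts Proposition~\ref{epsreg}. So the singular orbits are isolated.

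\emph{Step 3: the quotient.} Since $p$ is not fixed, some eigenfunction $s$ of non-zero weight has $s(p)>0$. Near $p$, the set $U$ where $s$ is real and positive is a slice for the action. The quotient $X'$ is locally $U$ modulo the finite stabilizer of $p$. The stabilizer acts effectively, because $\Psi$ has weight $-1$.

If $p$ is regular, $U$ is a smooth K\"ahler--Einstein surface. If $p$ is singular, so is $U\setminus\{p\}$, and by Step 2 its rescalings converge smoothly to flat cones. Apply the Gauss--Bonnet formula between two small, almost round cross-sections. The region between them is a product and the boundary terms are bounded. So $\int|\Rm|^2$ is finite near $p$. Euclidean volume growth and the Sobolev inequality are inherited from $P$. By the removable singularity theorem \cite[Theorem 5.1]{BKN}, the metric extends as an orbifold metric. The parallel complex structure extends as well.

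Finally, $s\mapsto s\Psi^m$ identifies functions of weight $m$ with sections of $K_{\rm orb}^m$, and it respects the norms and connections. The singular orbits have zero capacity. On $K_{\rm orb}^m$ we have $\nabla^*\nabla-2m=2\bar\p^*\bar\p$. So $H_m(P)$ is the space of holomorphic sections.
\end{proof}

\section{Proof of Main Theorem}\label{sec5}

Let $X$ be the union of the quotients $X_j$ of the thick components. We still have to exclude loss of volume and orbifold curves, and to construct the embeddings. The eigenfunctions themselves have no Hessian bound, so we replace them by solutions of a prescribed mean curvature equation.

\begin{lma}\label{graph}
Let $\delta>0$ be small, with $\Vol(M,g_i)-V_{\min}\le\delta^2$. Let $u\in C^\infty(M)$ satisfy $|u|+|\Delta u|\le1$. Then there are smooth functions $w$ and $\zeta$, with $|w|\le1$ and $0\le\zeta\le1$, such that
\[
\|1-\zeta\|_{W^{1,2}}\le C\delta,\qquad\int_{\{\zeta>0\}}|\nabla^2w|^2\le C,
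\]
\[
\|w-u\|_{L^2}+\|\zeta^2\nabla w-\nabla u\|_{L^2}\le C\sqrt\delta .
\]
\end{lma}
\begin{proof}
For a function $U$, put $v=\sqrt{1+|\nabla U|^2}$ and $\nu=\nabla U/v$. Its graph in $M\times\R$ has metric $\hat g=g+dU^2$, volume form $d\hat V=v\,dV$, second fundamental form $A=\nabla^2U/v$ and mean curvature $H=\dv\nu$. The Jacobi and Gauss equations give
\begin{align}
v\hat\Delta v^{-1}&=-|A|^2-\Ric(\nu,\nu)-\nu(H),\label{jacobi}\\
\hat R-2v\hat\Delta v^{-1}&=R+H^2+|A|^2+2\nu(H).\label{SY}
\end{align}
Let $\chi\in[0,1]$ be a smooth function of $|\nabla U|^2$ which is $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. With $f=u-\Delta u$, we solve
\begin{equation}\label{pmc}
H=U-\delta\chi f .
\end{equation}
The maximum principle gives $|U|\le\delta$. If $|\nabla U|>1$ at its maximum, then $\chi$ vanishes nearby, and \eqref{jacobi} gives $|\nabla U|^2/v\le\sup|\Ric|$. These bounds also hold with $f$ replaced by $tf$, $t\in[0,1]$. So a smooth solution exists by the Leray--Schauder method \cite[Chapters 11 and 13]{GT}. Multiplying \eqref{pmc} by $U$ gives
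\begin{equation}\label{area}
\int(v-1)\,dV\le\int\frac{|\nabla U|^2}v\,dV\le C\delta^2 .
\end{equation}

Let $\phi$ be the norm of the spinor of a monopole for $\hat g$. We have $\int\phi^2v\hat\Delta v^{-1}\,d\hat V\ge-\int|\nabla\phi|_{\hat g}^2\,d\hat V$. Combine this with \eqref{identity} for $\hat g$, Kato's inequality, \eqref{SY}, (i) and \eqref{area}:
\[
\int\Big(2|\nabla\phi|_{\hat g}^2+\big(|A|^2+2\nu(H)\big)\phi^2+2(1-\phi^2)^2\Big)d\hat V\le C\delta^2 .
\]
Here $\nu(H)\ge-\delta\,\nu(\chi f)$, and
\[
\int\nu(\chi f)\phi^2\,d\hat V=-\int\chi f\big(\phi^2\Delta U+2\phi\la\nabla U,\nabla\phi\ra\big)dV .
\]
On the support of $\chi$ the metrics $g$ and $\hat g$ are comparable, and $|\nabla^2U|\le C|A|$. So this term can be absorbed, and
\[
\int\Big(|\nabla\phi|_{\hat g}^2+|A|^2\phi^2+(1-\phi^2)^2\Big)d\hat V\le C\delta^2 .
\]
With \eqref{area}, this gives $\|1-\chi\|_{L^2}+\|1-\chi\phi\|_{W^{1,2}}\le C\delta$. Let $\zeta$ be a smooth function of $\chi\phi$ which is $0$ below $\frac14$ and $1$ above $\frac12$, and let $w=U/\delta$. On $\{\zeta>0\}$ we have $|\nabla U|\le1$ and $\phi\ge\frac14$. The first two estimates follow, and also $\|\zeta\nabla w\|_{L^2}\le C$.

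On $\{\zeta>0\}$ we have $|\Delta U-H|\le C|\nabla U||\nabla^2U|$. Put $Z=\zeta^2\nabla w-\nabla u$ and $z=\zeta^2w-u$. Then
\[
\dv Z=z+(1-\zeta^2\chi)f+O\big(\zeta|\nabla w|(|\nabla\zeta|+\delta|\nabla^2w|)\big).
\]
So $\|\dv Z-z\|_{L^1}\le C\delta$. Also $\|Z-\nabla z\|_{L^2}\le C\delta$ and $|z|\le2$. Integrating against $z$ gives $\|z\|_{W^{1,2}}^2\le C\delta$, which proves the last estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The eigenfunctions of weight zero are functions on $M$, and their limits separate the points of $P/S^1$. In this proof $\vp_k$ denotes only these. The volume measures of $g_i$ converge to a measure $\bar\mu$ on $P/S^1$, of mass $V_{\min}$. On $X_j$ it is $\kappa_j$ times the Riemannian measure, because the generic orbit has length $2\pi$. Let $X^\circ\subset X$ be the complement of the orbifold locus.

\emph{Step 1: almost isometric immersions.} Fix a small $\eta>0$. The orbifold locus has real codimension at least two. So there is $\beta\in C_c^\infty(X^\circ,[0,1])$ with $\int_X(1-\beta+|\nabla\beta|)\,d\bar\mu\le\eta$. Put $U=\{\beta>0\}$.

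The differentials of the $\vp_k$ span each cotangent space of $X^\circ$, since expansions of test functions converge in the Lipschitz norm. So for large $l$, the map $\Xi=(\vp_1,\dots,\vp_l)$ is an embedding near $\overline U$ and separates each point of $\overline U$ from all other points of $P/S^1$. Hence there are a tubular neighbourhood $\mathcal T\subset\R^l$ of $\Xi(U)$ with $\Xi^{-1}(\mathcal T)=U$, and a smooth map $\pi:\mathcal T\to U$ with $\pi\circ\Xi=\mathrm{id}$.

Apply Lemma~\ref{graph}, with $\delta=\delta_i\to0$, to fixed multiples of $\vp_1,\dots,\vp_l$ on $(M,g_i)$. After undoing the scaling, we get $W=(w_1,\dots,w_l)$ and cut-offs $\zeta_k$. On $W^{-1}(\mathcal T)$ define $F=\pi\circ W$ and
\[
e=|W-\Xi(F)|^2+\sum_k(1-\zeta_k)+\sum_{j,k}\big|\la\nabla w_j,\nabla w_k\ra-\gamma_{jk}(F)\big|^2 .
\]
Put $G=e/s+1-\beta(F)$, where $s>0$ is small and fixed. Then $\{G\le\frac34\}$ is compact, and $dF\,g_i^{-1}dF^{\top}$ is close to $g_X^{-1}$ on it. Since the dimensions agree, $|F^*g_X-g_i|\le\eta$ there if $s$ is small enough.

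By Lemma~\ref{graph}, the joint distribution of $W$, $\zeta_k$ and $\la\nabla w_j,\nabla w_k\ra$ converges to that of $\Xi$, $1$ and $\gamma_{jk}$. So $e\to0$ in measure on $\{G\le\frac34\}$. On this set $\zeta_k>0$, $|\nabla w_k|\le C$, and
\[
|\nabla e|\le C\sqrt e\,\Big(1+\sum_k|\nabla^2w_k|\Big)+\sum_k|\nabla\zeta_k| .
\]
The Hessian bound of Lemma~\ref{graph} shows that the integral of $|\nabla e|$ tends to zero. Hence $\limsup\int_{\{G\le3/4\}}|\nabla G|\le2\eta$. By the coarea formula there is a regular value $t\in(\frac12,\frac34)$ with $\cH^3(\{G=t\})\le9\eta$ for large $i$. We take the domain $\{G<t\}$.

Let $\eta\to0$ and $l\to\infty$ slowly. We obtain smooth domains $\Omega_i'\subset M$ and immersions $F_i:\overline{\Omega_i'}\to X^\circ$ with
\[
\sup|F_i^*g_X-g_i|\to0,\qquad\cH^3(\p\Omega_i')\to0,\qquad(F_i)_*(dV_{g_i}|_{\Omega_i'})\rightharpoonup\bar\mu|_X .
\]

\emph{Step 2: no loss of volume.} Let $n_i(x)$ be the number of preimages of $x$ in $\Omega_i'$. This is an integer-valued function whose total variation is at most $2\cH^3(\p\Omega_i')\to0$. On $X_j$ it converges weakly to $\kappa_j$. By compactness in $BV$ it converges in $L^1_{\rm loc}(X^\circ)$. So each $\kappa_j$ is a positive integer.

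By Baily's theorem \cite{Baily}, $X$ is a union of normal projective surfaces and $K_{\rm orb}$ is ample. As $\mathbb Q$-divisors, $K_{\rm orb}=K_X+E$, where $E=\sum(1-1/q_a)E_a$ and the $E_a$ are the orbifold curves, of orders $q_a$. For large and sufficiently divisible $m$, the Riemann--Roch formula gives
\begin{equation}\label{RR}
h^0(X,K_{\rm orb}^m)=\frac{m(m-1)}2K_{\rm orb}^2+\frac m2K_{\rm orb}\cdot E+\chi(\cO_X).
\end{equation}
By \eqref{dimH}, Lemma~\ref{thin} and Proposition~\ref{orbifold}, the left side is $N(m)+o(m^2)$. So $K_{\rm orb}^2=c^2$, and $\Vol(X)=2\pi^2K_{\rm orb}^2=V_{\min}$. Therefore
\[
V_{\min}=\bar\mu(P/S^1)\ge\sum_j\kappa_j\Vol(X_j)\ge\Vol(X)=V_{\min}.
\]
Thus every $\kappa_j$ is one. Since $\mu$ has full support, every component of $P$ is thick. This proves (b).

\emph{Step 3: no orbifold curves.} Now $h^0(X,K_{\rm orb}^m)=N(m)$ for all $m\ge2$. Comparing with \eqref{RR} gives $K_{\rm orb}\cdot E=0$ and $\chi(\cO_X)=(c^2-\tau)/8$. As $K_{\rm orb}$ is ample, $E=0$. So $X$ has finitely many singular points and $K_{\rm orb}=K_X$. This proves (c).

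\emph{Step 4: embeddings.} The function $n_i$ is locally constant away from $\Sigma_i=F_i(\p\Omega_i')$. Let $\Omega_i\subset\Omega_i'$ be the preimage of the open set $\{n_i=1\}\setminus\Sigma_i$. Then $F_i$ is an embedding on $\Omega_i$. Since $n_i\to1$ in measure, the volumes of $F_i(\Omega_i)$ and $\Omega_i$ tend to $V_{\min}$.

The map $F_i$ is also injective on $\overline{\Omega_i}\cap\Omega_i'$. Indeed, a second preimage would persist for the images of nearby points of $\Omega_i$. It sends $\p\Omega_i\cap\Omega_i'$ into $\Sigma_i$. So $\cH^3(\p\Omega_i)\le C\cH^3(\p\Omega_i')\to0$. This proves (a).
\end{proof}

Part (c) also shows that \eqref{lebrun} cannot be approached without degeneration when the characteristic numbers are not those of a suitable algebraic surface. Symplectic manifolds in the following range can be built by Gompf's symplectic sums \cite{Gompf}.

\begin{thm}
Let $M$ be a closed connected symplectic four-manifold with $b^+>1$ and Euler characteristic $e$, such that $0<c_1^2<\frac14(e+\tau)-3$. For every $\Lambda$ there is $\delta>0$ with the following property. Every metric on $M$ which satisfies $R\ge-4$, the inequality (iii) and $\lambda_1(-\Delta)\ge\Lambda^{-1}$ has volume at least $2\pi^2c_1^2+\delta$.
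\end{thm}
\begin{proof}
Otherwise Theorem~\ref{main} gives a limit $X$, which is connected by (b). It has $\chi(\cO_X)=\frac14(e+\tau)$, so $h^0(K_X)\ge\chi(\cO_X)-1$. Multiplication of sections on an irreducible variety gives $h^0(2K_X)\ge2h^0(K_X)-1$. By (c), $c_1^2+\chi(\cO_X)\ge2\chi(\cO_X)-3$, a contradiction.
\end{proof}

\end{document}
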